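\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\KS}{K_{\mathcal{S}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mat}{\mathfrak{M}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rank}{\operatorname{rank}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Unbounded orbits]{Closures of unbounded orbits of maximal tori and values of decomposable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field which is not a CM-field, let $\cS$ be a finite set of at least three places including the archimedean ones, and let $\OO$ be the ring of $\cS$-integers. Tomanov proved that the countably many locally divergent orbits of the diagonal group on $\SL_n(\KS)/\SL_n(\OO)$ have homogeneous closures. We prove the same for \emph{every} unbounded orbit which does not split into rational blocks, and we identify the closure. This reduces the homogeneity problem on these spaces to the conjecture that bounded orbits are compact. For a general semisimple group we obtain Tomanov's two-sided bound for the closure assuming divergence at one place instead of all places. As an application, the set of values of a decomposable form on $\OO^n$ is dense in $\KS$ unless $0$ is isolated in it.
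\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is a number field, $\cS$ is a finite set of places of $K$ including the archimedean ones, $r=\#\cS$, $\OO$ is the ring of $\cS$-integers and $\KS=\prod_{v\in\cS}K_v$. Let $\G$ be a connected semisimple $K$-group with a maximal $K$-split torus $\T$. We assume that $\rank_{K_v}\G=\rank_K\G>0$ for all $v\in\cS$. Write $G=\G(\KS)=\prod G_v$ and $T=\T(\KS)=\prod T_v$. Fix a subgroup $\Gamma$ of $\G(K)$ commensurable with $\G(\OO)$, and let $\pi:G\to G/\Gamma$ be the projection. We study the closures of the $T$-orbits on $G/\Gamma$. A closure is \emph{homogeneous} if it is an orbit of a closed subgroup of $G$.

The orbit $T_v\pi(g)$ is \emph{divergent} if its orbit map is proper. By \cite{T1} (see also \cite[Theorem 1.1]{T3}) this happens exactly when $g_v\in\mathcal N_{G_v}(T_v)\G(K)$, that is, when $g_v^{-1}\T g_v$ is defined and split over $K$. If it happens for all $v\in\cS$, the orbit $T\pi(g)$ is \emph{locally divergent}. Our assumption on the ranks is necessary for such orbits to exist. Extending his work \cite{T2} on $\mathbf{SL}_2$, G.~Tomanov proved the following.

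\begin{thm}[{\cite[Theorems 1.3, 1.4 and \S6]{T3}}]\label{tom}
Let $r\ge3$, let $K$ not be a CM-field, and let $T\pi(g)$ be locally divergent. There are $h_1,h_2\in\mathcal N_G(T)\G(K)$ and connected reductive $K$-subgroups $\HH_1,\HH_2$ of $\G$, both of $K$-rank $\rank_K\G$ and of equal semisimple $K$-ranks, such that
$$h_2H_2\pi(e)\subset\overline{T\pi(g)}\subset h_1H_1\pi(e).$$
Here $H_1=\HH_1(\KS)$, $H_2$ has finite index in $\HH_2(\KS)$, and the two outer orbits are closed and $T$-invariant. If $\G=\mathbf{SL}_n$, then $\overline{T\pi(g)}$ is homogeneous.
\end{thm}

Margulis conjectured that orbit closures of higher rank split tori are homogeneous in the absence of rank one factors \cite[Conjecture 1]{M}. Counterexamples were found by Maucourant \cite{Mau}, Shapira \cite{Sh} and Tomanov \cite{T2,T3}. The positive results on individual orbits that we know of start from special information about the orbit. Theorem \ref{tom} requires $g$ to be rational at every place, and for $\mathbf{SL}_n$ it concerns only countably many orbits. Lindenstrauss and Weiss \cite{LW}, developing the isolation theorem of Cassels and Swinnerton-Dyer \cite{CS}, proved homogeneity on $\SL_n(\R)/\SL_n(\Z)$, $n\ge3$, when the closure is known to contain a compact orbit. A recent density theorem over $\Q$, under a genericity condition and with at least $2n+1$ primes, is given in \cite[Theorem 1.3]{DGL}. The measure classifications of \cite{EKL,EL} require positive entropy.

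We show that for $r\ge3$ unboundedness can take the place of such information. Our standing assumptions are $r\ge3$ and
\begin{itemize}
\item[(U)] \emph{no subgroup of finite index in $\OO^*$ lies in a proper subfield of $K$.}
\end{itemize}
Condition (U) holds if $K$ is not a CM-field. It also holds for a CM-field if some finite place in $\cS$ is split over the maximal totally real subfield (see \S2.1).

For general $\G$, one place is enough.

\begin{thm}\label{general}
Let $r\ge3$ and let $K$ not be a CM-field. Suppose that $x=\pi(g)$ satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] for at least one $v\in\cS$ the torus $g_v^{-1}\T g_v$ lies in a minimal parabolic $K$-subgroup of $\G$ (for instance, $T_vx$ is divergent);
\item[(ii)] $\rank_K\G=1$ and $Tx$ is unbounded;
\item[(iii)] $\overline{Tx}$ contains a locally divergent orbit.
\end{enumerate}
Then there are $h\in\mathcal N_G(T)\G(K)$, connected reductive $K$-subgroups $\HH\subset\M$ of $\G$, both of $K$-rank $\rank_K\G$ and of equal semisimple $K$-ranks, and a subgroup $H$ of finite index in $\HH(\KS)$, such that
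$$hH\pi(e)\subset\overline{Tx}\subset h\M(\KS)\pi(e).$$
The two outer orbits are closed and $T$-invariant.
\end{thm}

Our main result concerns $\G=\mathbf{SL}_n$, with $\T$ diagonal, and makes no rationality assumption. Let $D$ be the algebra of diagonal matrices over $\KS$. For $x=\pi(g)$ put
$$V_x=gK^n\subset\KS^n,\qquad E(x)=\{a\in D: aV_x\subset V_x\}.$$
The $K$-algebra $E(x)$ is commutative, reduced and finite dimensional, so it is a product of fields $L_1\times\dots\times L_l$. We call the identity elements $p_j\in L_j$ the \emph{blocks} of $x$. Let $d_j=\dim_{L_j}p_jV_x$. The centralizer $C(x)$ of $E(x)$ in $G$ is
$$C(x)=T\,H_{L_1}\cdots H_{L_l},\qquad H_{L_j}\cong\SL_{d_j}(L_j\otimes_K\KS)$$
(see \S6.1). The orbit $C(x)x$ is closed, so it contains $\overline{Tx}$. For an idempotent $p\in E(x)$, let $T_p$ be the group of elements of $T$ acting trivially on $(1-p)\KS^n$. We call $p$ \emph{bounded} if $T_px$ is relatively compact, and \emph{unbounded} otherwise.

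\begin{thm}\label{main}
Let $\G=\mathbf{SL}_n$, let $r\ge3$ and assume {\rm(U)}. For every $x\in G/\Gamma$ and every unbounded block $p_j$ of $x$, the set $\overline{Tx}$ is $H_{L_j}$-invariant. In particular, if each block is unbounded or has $d_j=1$, then
$$\overline{Tx}=C(x)x.$$
\end{thm}

\begin{cor}\label{cor}
Under the assumptions of Theorem \ref{main} the following hold.
\begin{enumerate}
\item[(a)] If $x$ has a single block and $Tx$ is unbounded, then $\overline{Tx}=C(x)x$. If moreover $n$ is prime, then $Tx$ is dense. For $n=2$, every unbounded orbit is closed or dense.
\item[(b)] If $x$ satisfies condition {\rm(i)} of Theorem \ref{general}, then $\overline{Tx}=C(x)x$.
\item[(c)] If all bounded diagonal orbits on $\SL_m(\KS)/\SL_m(\OO)$, $m\le n$, are compact, then all $T$-orbit closures in $G/\Gamma$ are homogeneous.
\end{enumerate}
\end{cor}

Part (b) already contains the last assertion of Theorem \ref{tom}. The hypothesis of (c) is the $\cS$-adic form of the conjecture of Cassels, Swinnerton-Dyer and Margulis \cite[Conjecture 9]{M}. We do not prove it. Neither $r\ge3$ nor (U) can be dropped from Theorem \ref{main} (see \S8).

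We turn to the application. A \emph{decomposable form} is a product $f=(f_v)=l_1\cdots l_m$ of $m\ge 1$ linear forms in $n$ variables over $\KS$ which are linearly independent at every place. It is \emph{rational} if it is a $\KS$-multiple of a form over $K$. Tomanov conjectured that $f(\OO^n)$ is dense in $\KS$ if $r\ge3$, $K$ is not a CM-field and $f$ is not rational. He proved this when \emph{every} $f_v$ is a multiple of a product of linear forms over $K$ \cite[Conjecture 1 and Theorem 1.5]{T3}.

\begin{thm}\label{forms}
Let $r\ge3$, assume {\rm(U)}, and let $f$ be any decomposable form. Then either $0$ is an isolated point of $f(\OO^n)$, or $f(\OO^n)$ is dense in $\KS$. In particular, $f(\OO^n)$ is dense if $f$ is not rational and at least one $f_v$ is a multiple of a product of linear forms over $K$.
\end{thm}

The proofs start by using reduction theory to show that the closure of an unbounded orbit meets a compact nilmanifold on which the units act. There we apply the theorem of Furstenberg \cite{F} and Berend \cite{Be}, which has been used in related Diophantine problems in \cite{EK,Sh}. This gives a point of the closure with a large stabilizer in $T$. From that point we enlarge the closure by isolation arguments in the manner of \cite{CS,LW}. The main difficulty is that the point may have bounded blocks whose orbits are not known to be compact. It is overcome in \S6.2. Two further ideas come from \cite{T2,T3}: the units are not discrete at a single place when $r\ge3$, which yields curves approximating long unipotent segments, and the theorem of Shah and Weiss \cite{SW} leads from unipotent to semisimple groups. Theorem \ref{tom} itself is used only in the proof of Theorem \ref{general}.

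\section{Preliminaries: notation and standard facts}

\subsection{Numbers}
Let $|\cdot|_v$ be the normalized absolute values, and put $\|a\|=\prod_v|a_v|_v$ for $a\in\KS$. Thus $\|a\|\ge1$ for nonzero $a\in\OO$. We fix an archimedean place $v_0$. The letter $\Delta$ always denotes a subgroup of finite index in $\OO^*$. By Dirichlet's theorem $\Delta$ has rank $r-1$, and for positive reals $c_v$ with $\prod c_v=1$ there is $\xi\in\Delta$ with
\begin{equation}\label{dir}
|\xi|_v\asymp c_v\qquad(v\in\cS),
\end{equation}
the implied constants depending only on $\Delta$.

Suppose that $\Delta$ lies in a proper subfield $F$. Then the rings of integers of $F$ and $K$ have unit groups of equal rank, so $F$ is totally real and $K$ is a totally imaginary quadratic extension of $F$. Moreover no prime in $\cS$ is split over $F$, since a generator of a power of such a prime has no nontrivial power in $F$. This proves the claims made after (U).

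\subsection{Rational submodules}
For a finite dimensional $K$-space $V$ write $V_v=V\otimes K_v$ and $V_\cS=\bigoplus_vV_v$. A $\KS$-submodule of $V_\cS$ is \emph{rational} if it is spanned by elements of $V$. The \emph{hull} $\widehat W$ of a submodule $W$ is the smallest rational submodule containing it.

\begin{lem}\label{hull}
Let $\Lambda\subset V$ be an $\cS$-arithmetic subgroup and $W\subset V_\cS$ a $\KS$-submodule. The closure of the image of $W$ in $V_\cS/\Lambda$ is the image of $\widehat W$.
\end{lem}

{\bf Proof.} The image of $\widehat W$ is compact. Let $\psi$ be the restriction to $\KS$ of the standard character of the adeles of $K$. Every character of $V_\cS/\Lambda$ has the form $\psi\circ\ell$, where $\ell$ is a $K$-linear form on $V$. As $\psi$ is nontrivial on each $K_v$, this character is trivial on $W$ only if $\ell(W)=0$, and then $\ell(\widehat W)=0$. \qed

\subsection{Groups}
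We use the following facts from \cite{Bo2,PR}. If $\HH$ is a reductive $K$-subgroup of $\G$, the map $\HH(\KS)/(\Gamma\cap\HH)\to G/\Gamma$ is proper. The quotient $\HH(\KS)/(\Gamma\cap\HH)$ has finite volume if $\HH$ is semisimple, and is compact if $\HH$ is unipotent or a $K$-anisotropic torus. Conjugation by $\G(K)$ preserves the commensurability class of $\Gamma$.

Elements of $\mathcal N_G(T)$ permute the $T$-orbits, and all our constructions are equivariant under them. We may therefore translate an orbit by such an element when convenient.

\subsection{$K$-roots and cocharacters}
Fix a minimal parabolic $K$-subgroup $\mathbf P\supset\T$, with simple roots $\Pi$. It is also minimal over each $K_v$. Let $U^+$ and $U^-$ be the groups of $\KS$-points of the unipotent radicals of $\mathbf P$ and of its opposite. The Bruhat decomposition \cite[21.15]{Bo} gives
\begin{equation}\label{bruhat}
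G=\mathcal N_G(T)\,U^-U^+.
\end{equation}
By reduction theory (\cite{Bo2}, \cite[Chapters 4 and 5]{PR}) there are a compact set $\Omega\subset G$ and a finite set $\Sigma\subset\G(K)$ such that
\begin{equation}\label{siegel}
G=\Omega A\Sigma\Gamma,\qquad A=\{a\in T:\|\alpha(a)\|\le1\text{ for all }\alpha\in\Pi\}.
\end{equation}

Let $\lambda=(\lambda_v)_{v\in\cS}$ be a family of cocharacters of $\T$, viewed as a homomorphism $\KS^*\to T$. Let $Z_\lambda\subset G$ be its centralizer, and let $U_\lambda\subset G$ be the unipotent group whose Lie algebra is the sum of its positive weight spaces. We call $\lambda$ \emph{rational at} $y=\pi(g)$ if all the $g_v^{-1}\lambda_vg_v$ come from one cocharacter $\lambda^g$ of $\G$ defined over $K$. Such $\lambda$ form a free abelian group $R(y)$, and $R(\pi(gq))=R(\pi(g))$ for $q\in\G(K)$.

Let $\lambda\in R(y)$. The orbit $Z_\lambda y$ is closed and $\lambda$ is rational at each of its points. Hence
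\begin{equation}\label{mono}
R(y)\subset R(y')\quad\text{for all }y'\in\overline{Ty}.
\end{equation}
For a suitable $\Delta$, the group $\lambda(\Delta)$ fixes every point of $Z_\lambda y$. Also, $g^{-1}U_\lambda g=\U(\KS)$ for a unipotent $K$-group $\U$. The map $u\mapsto\pi(gu)$ identifies $\U(\KS)/(\Gamma\cap\U)$ with $U_\lambda y$, and under this identification $\lambda(\xi)$, $\xi\in\Delta$, acts as conjugation by $\lambda^g(\xi)$.

\section{On the action of the group of units}

In the first three lemmas $\mathbf{GL}_1$ acts $K$-linearly on a finite dimensional $K$-space $V$. We write the action as $\xi\cdot w$.

\begin{lem}\label{single}
Suppose that all weights are nonzero, and let $w_i\to0$ be nonzero vectors of $V_\cS$. After passing to a subsequence, there are $v\in\cS$ and $\xi_i\in\Delta$ such that $\xi_i\cdot w_i$ converges to a nonzero vector of $V_v$ whose weights all have the same sign.
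\end{lem}

{\bf Proof.} Fix a basis of weight vectors. Let $\varepsilon_i$ be the maximum of $|c|_v^{1/|j|}$ over all $v$ and all coordinates $c$ of $w_i$ at $v$, where $j$ is the weight of $c$. We may assume that the maximum is always attained at the same place $v$ and the same coordinate. Inverting the action if necessary, we may assume that its weight is positive. By (\ref{dir}) choose $\xi_i$ with
$$|\xi_i|_v\asymp\varepsilon_i^{-1},\qquad|\xi_i|_{v'}\asymp\varepsilon_i^{1/(r-1)}\quad(v'\ne v).$$
The coordinates of $\xi_i\cdot w_i$ of positive weight at $v$ are bounded, and one of them is bounded away from $0$. Those of negative weight at $v$, and those of positive weight at $v'$, tend to $0$. A coordinate of weight $-j<0$ at $v'$ has absolute value $O(\varepsilon_i^{j(r-2)/(r-1)})$, which tends to $0$ because $r\ge3$. \qed

\medskip

In the next two lemmas the weights are positive, and $\Lambda\subset V$ is a $\Delta$-invariant $\cS$-arithmetic subgroup.

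\begin{lem}\label{line}
Let $0\ne w\in V_v$, and let $w'$ be its nonzero component of highest weight. Let $B$ be the image in $V_\cS/\Lambda$ of the hull of $K_vw'$. Then the closure $F$ of the image of $\Delta\cdot w$ contains a coset of $B$. If $w=w'$, then $F=B$.
\end{lem}

{\bf Proof.} Let $k$ be the closure of $\Q$ in $K_v$ and $b$ the weight of $w'$. Discrete subgroups of $K_v^*$ have rank at most one, so the closure of $\Delta$ in $K_v^*$ is not discrete. It therefore contains $\exp(sc)$ for some $c\in K_v^*$ and all small $s\in k$. Choose $\xi_i\in\Delta$ with $|\xi_i|_v\to\infty$. Passing to a subsequence, we find $\epsilon_i\in k^*$ with $\epsilon_i\xi_i^b\to\eta\in K_v^*$, and we may assume that $\xi_i\cdot w\to z$ in $V_\cS/\Lambda$. Write $w=\sum w_j$ as a sum of weight vectors. For every $s\in k$,
$$(\xi_i\exp(s\epsilon_ic))\cdot w-\xi_i\cdot w=\sum_j\xi_i^j(\exp(js\epsilon_ic)-1)w_j\longrightarrow sw'',$$
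where $w''=bc\eta w'$. Thus $F$ contains $z+kw''$, and hence $\xi\cdot z+k\xi^bw''$ for all $\xi\in\Delta$.

Let $\chi$ be a nontrivial character of $B$. The elements $a\in K$ with $\chi(kaw'')=1$ form a $\Q$-subspace $K_\chi$. It is proper, because $Kw''$ has dense image in $B$ by Lemma \ref{hull}. The group $\{\xi^b:\xi\in\Delta\}$ is not covered by finitely many proper $\Q$-subspaces. Otherwise the identity component of its Zariski closure over $\Q$ would lie in one of them. A subgroup of finite index would then span a proper $\Q$-subalgebra of $K$, contradicting (U).

Enumerate the nontrivial characters $\chi_1,\chi_2,\dots$ of $B$, and choose $\zeta_i\in\Delta$ with $\zeta_i^b\notin K_{\chi_1}\cup\dots\cup K_{\chi_i}$. The Haar measures of the closures of $k\zeta_i^bw''$ in $B$ converge to that of $B$, since their Fourier coefficients do. So $F\supset z'+B$ for any limit point $z'$ of $\zeta_i\cdot z$. If $w=w'$, then also $F\subset B$. \qed

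\medskip

The images of elements of $V$ are the \emph{rational points} of $V_\cS/\Lambda$. They are dense, and each has a finite $\Delta$-orbit. The next lemma is a case of Berend's theorem \cite{Be}. We include the short deduction, which follows Furstenberg's argument \cite{F} in the form given by Boshernitzan \cite{Bos}.

\begin{lem}\label{berend}
Let $\dim V=1$, and let $F\subset V_\cS/\Lambda$ be nonempty, closed and $\Delta$-invariant. Then $F$ contains a rational point. If $F$ is infinite, then $F=V_\cS/\Lambda$.
\end{lem}

{\bf Proof.} A closed invariant set accumulating at $0$ is everything, by Lemmas \ref{single} and \ref{line}. Shrinking $\Delta$ and translating, we get the same conclusion for a set accumulating at any rational point. Also, a point fixed by a unit of infinite order is rational.

Suppose that $F$ contains no rational point. Let $q_1,\dots,q_m$ be rational points, and shrink $\Delta$ so that it fixes them. Put $F_0=F$ and $F_i=F_{i-1}\cap(F_{i-1}-q_i)$. If $F_{i-1}$ is nonempty, it is infinite. Then $F_{i-1}-F_{i-1}$ accumulates at $0$ and is everything, so $F_i$ is nonempty. Hence $F$ contains a translate of $\{q_1,\dots,q_m\}$. These finite sets can be made arbitrarily dense, so $F=V_\cS/\Lambda$, a contradiction.

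If $F$ is infinite, apply the first assertion to its set of accumulation points. \qed

\begin{prop}\label{nil}
Let $\mathbf{GL}_1$ act over $K$ by automorphisms on a unipotent $K$-group $\U$, with positive weights on its Lie algebra. Let $\Lambda\subset\U(K)$ be a $\Delta$-invariant $\cS$-arithmetic subgroup, and let $F\subset\U(\KS)/\Lambda$ be nonempty, closed and $\Delta$-invariant.
\begin{enumerate}
\item[(a)] $F$ contains a rational point $q\Lambda$, $q\in\U(K)$.
\item[(b)] If $F$ is infinite, it contains $\W(\KS)q\Lambda$ for some $q\in\U(K)$ and some $\mathbf{GL}_1$-stable $K$-subgroup $\W$ of dimension one.
\end{enumerate}
\end{prop}

{\bf Proof.} A rational point $q\Lambda$ is fixed by a subgroup of finite index in $\Delta$. Passing to this subgroup and replacing $\Lambda$ by $q\Lambda q^{-1}$, we can always move it to the origin. We argue by induction on $\dim\U$. Choose a stable central $K$-subgroup $\mathbf Z$ of dimension one, and let $F'$ be the image of $F$ in the corresponding quotient of $(\U/\mathbf Z)(\KS)$.

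(a) By induction $F'$ contains a rational point. Move it to the origin and apply Lemma \ref{berend} to the fibre above it.

(b) First let $\U$ be abelian, and identify it with its Lie algebra. By (a) we may assume that $0$ is an accumulation point of $F$. By Lemmas \ref{single} and \ref{line}, $F$ contains an orbit of $\W(\KS)$, where $\W$ is a $K$-line in a weight space. The points whose $\W(\KS)$-orbit lies in $F$ form a nonempty closed invariant set, and we apply (a) to it.

Now let $\U$ be arbitrary. If $F'$ is finite, shrink $\Delta$ so that it fixes each point of $F'$. These points are rational by (a). One of the fibres of $F$ is infinite, and Lemma \ref{berend} gives the assertion with $\W=\mathbf Z$. If $F'$ is infinite, we may assume by induction that it contains the orbit of the origin under a stable one-dimensional $K$-subgroup of $\U/\mathbf Z$. The preimage $\U'$ of this subgroup has dimension two, so it is abelian. The set $F\cap(\U'(\KS)\Lambda/\Lambda)$ is infinite, and the abelian case applies. \qed

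\section{Accumulation points of unbounded orbits}

In this section $x=\pi(g)$ and $X=\overline{Tx}$.

\begin{prop}\label{cusp}
If $Tx$ is unbounded, then $R(y)\ne\{1\}$ for some $y\in X$.
\end{prop}

{\bf Proof.} Let $x_i\in Tx$ leave every compact set. By (\ref{siegel}) we may assume that $x_i=c_ia_i\pi(\sigma)$, where $c_i$ converges, $a_i\in A$ and $\sigma\in\G(K)$. The set $U^-\mathcal Z_G(T)U^+$ is open. By (\ref{bruhat}), after a translation by $\mathcal N_G(T)$ we can write $c_i=u_i^-z_iu_i^+$, with convergent sequences $u_i^\pm\in U^\pm$ and $z_i\in\mathcal Z_G(T)$.

The simple roots map $T\cap\sigma\Gamma\sigma^{-1}$ onto a group commensurable with $(\OO^*)^\Pi$. By (\ref{dir}) there are $b_i\in a_i(T\cap\sigma\Gamma\sigma^{-1})$ with
$$|\alpha(b_i)|_v\asymp\|\alpha(a_i)\|^{1/r}\le1\qquad(\alpha\in\Pi,\ v\in\cS).$$
Since $x_i=c_ib_i\pi(\sigma)$, the sequence $b_i$ is unbounded. Passing to a subsequence, we find $\alpha_0\in\Pi$ with $\alpha_0(b_i)\to0$ at \emph{every} place. Let $\lambda$ be a cocharacter of $\T$, taken the same at all places, which is positive on $\alpha_0$ and zero on the other simple roots. We have
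$$b_i^{-1}x_i\in(b_i^{-1}u_i^-b_i)\,z_i\,U^+\pi(\sigma).$$
The sequence $b_i^{-1}u_i^-b_i$ is bounded, and its limit points lie in $Z_\lambda$. The orbit $U^+\pi(\sigma)$ is compact, and $U^+\subset Z_\lambda U_\lambda$. Hence $X$ meets $U_\lambda\pi(z\sigma)$ for some $z\in Z_\lambda$. Now $\lambda\in R(\pi(z\sigma))$. By Proposition \ref{nil}(a), $X$ contains $y=\pi(z\sigma q)$ for some $q\in\G(K)$, and $\lambda\in R(y)$. \qed

\begin{prop}\label{oneplace}
Each of the conditions {\rm(i)} and {\rm(ii)} of Theorem \ref{general} implies {\rm(iii)}.
\end{prop}

{\bf Proof.} If $\dim\T=1$ and $R(y)\neq\{1\}$, then $Ty$ is locally divergent. So (ii) implies (iii) by Proposition \ref{cusp}.

Assume (i). The Weyl group is transitive on the minimal parabolic $K_v$-subgroups containing $\T$. Hence $g_v\in\mathcal N_{G_v}(T_v)\mathbf P(K_v)\sigma$ for some $\sigma\in\G(K)$. Applying (\ref{bruhat}) at the other places and translating, we may assume that $x=u^-u^+\pi(\sigma)$, with $u^\pm\in U^\pm$ and $u^-_v=e$. Let $\lambda$ be a cocharacter of $\T$ positive on $\Pi$. Choose a unit $\xi$ such that $\lambda(\xi)$ fixes $\pi(\sigma)$ and $|\xi|_{v'}>1$ for all $v'\ne v$. Then $\lambda(\xi^i)u^-\lambda(\xi^{-i})\to e$, so $X$ meets the compact orbit $U^+\pi(\sigma)$. By Proposition \ref{nil}(a), $X$ contains a point of $\pi(\G(K))$. Its orbit is locally divergent. \qed

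\begin{prop}\label{isolation}
Let $y\in X$ and $\lambda\in R(y)\setminus R(x)$. After replacing $\lambda$ by $\lambda^{-1}$ if necessary, there are $v\in\cS$ and $e\ne u\in U_\lambda\cap G_v$ with $uy\in X$. In particular, $X\cap U_\lambda y$ is infinite.
\end{prop}

{\bf Proof.} Let $x_i\in Tx$ converge to $y$. For large $i$ write
$$x_i=\exp(w_i^+)\exp(w_i^-)z_iy,$$
where $w_i^\pm\to0$ in the Lie algebra of $U_{\lambda^{\pm1}}$ and $z_i\to e$ in $Z_\lambda$. Since $\lambda\notin R(x_i)$, we have $(w_i^+,w_i^-)\ne0$. If $\lambda(\xi)$ fixes $y$, then
$$\lambda(\xi)x_i=\exp(\xi\cdot w_i^+)\exp(\xi\cdot w_i^-)z_iy.$$
Lemma \ref{single} now produces $u$. Finally, as $|\xi|_v\to0$, the nontrivial elements $\lambda(\xi)u\lambda(\xi)^{-1}$ tend to $e$. They give infinitely many points of $X\cap U_\lambda y$. \qed

\section{Proof of Theorem \ref{general}}

We keep the notation $X=\overline{Tx}$. By Proposition \ref{oneplace} we may assume (iii). The given locally divergent orbit may be closed, and we first replace it by a better one.

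\begin{prop}\label{best}
There is $y\in X$ such that $Ty$ is locally divergent and $R(y)=R(x)$.
\end{prop}

{\bf Proof.} Among the points of $X$ with locally divergent orbit, choose $y$ with $R(y)$ of least rank. In this proof we write $y=\pi(g)$. Suppose that there is $\lambda\in R(y)\setminus R(x)$. Choose its sign as in Proposition \ref{isolation}, and let $\U$ be as in \S2.4. By Proposition \ref{nil}(b), $X$ contains $\pi(g\W(\KS)q)$, where $q\in\G(K)$ and $\W$ is a nontrivial $K$-subgroup of $\U$. Take $e\ne u\in\W(K)$. Define $g'$ by $g'_{v_0}=g_{v_0}u$ and $g'_v=g_v$ for $v\ne v_0$. Then $y'=\pi(g'q)$ lies in $X$ and has a locally divergent orbit.

Let $\mu\in R(y')$ and $\mu_0=\mu^{g'}$. The cocharacter $\mu_0$ takes values in $g_v^{-1}\T g_v$ for $v\ne v_0$, and $u\mu_0u^{-1}$ takes values in $g_{v_0}^{-1}\T g_{v_0}$. All these tori centralize $\lambda^g$. Therefore $u\mu_0(s)u^{-1}\mu_0(s)^{-1}$ lies both in $\U$ and in the centralizer of $\lambda^g$, so it is trivial. Thus $\mu_0$ commutes with $u$. It follows that $\mu\in R(y)$ and that $\mu$ is not a nontrivial power of $\lambda$. Hence $R(y')$ has smaller rank than $R(y)$, a contradiction. By (\ref{mono}), $R(y)=R(x)$. \qed

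\medskip

Apply Theorem \ref{tom} to this $y$, and put $\rho=\rank R(x)$. For a connected reductive $K$-group, let $c(\cdot)$ denote the dimension of its split centre, that is, of its maximal central $K$-split torus. This is the $K$-rank minus the semisimple $K$-rank, so $c(\HH_1)=c(\HH_2)$.

Write $h_1\in\mathcal N_G(T)\sigma$ with $\sigma\in\G(K)$. The $T$-invariance of $h_1H_1\pi(e)$ gives $\sigma^{-1}T\sigma\subset H_1\Gamma$. By Baire's theorem $\sigma^{-1}\T\sigma\subset\HH_1$. This maximal $K$-split torus contains the split centre of $\HH_1$. For each cocharacter $\lambda_0$ of that centre, $h_1\lambda_0h_1^{-1}$ is rational at every point of $h_1H_1\pi(e)$, in particular at $y$. Hence $c(\HH_1)\le\rho$.

By (\ref{mono}), $R(x)\subset R(\pi(h_2))$. The cocharacters $\lambda^{h_2}$, $\lambda\in R(x)$, generate a $K$-split torus of dimension $\rho$. Let $\M$ be its centralizer. The orbit of $x$ under $\bigcap_{\lambda\in R(x)}Z_\lambda$ is closed and $T$-invariant. It contains $\pi(h_2)$, so it equals $h_2\M(\KS)\pi(e)$. Thus
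$$h_2H_2\pi(e)\subset X\subset h_2\M(\KS)\pi(e).$$
By Baire's theorem again, $\HH_2\subset\M$. Having full $K$-rank, $\HH_2$ contains the split centre of $\M$. Therefore
$$\rho\le c(\M)\le c(\HH_2)=c(\HH_1)\le\rho.$$
The theorem follows with $h=h_2$ and $H=H_2$. The common semisimple $K$-rank is $\rank_K\G-\rho$. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

Let $\G=\mathbf{SL}_n$. Let $\Mat$ be the algebra of $n\times n$ matrices over $\KS$, with matrix units $e_{ij}$. A point $y$ defines $K$-structures $V_y$ on $\KS^n$ and $\operatorname{End}_K(V_y)$ on $\Mat$. Rationality and hulls \emph{at $y$} refer to these. A \emph{coordinate submodule} of $\KS^n$ or $\Mat$ is one spanned at each place by standard basis vectors or by matrix units. The spanning set may depend on the place.

\subsection{Blocks and subfields}
By a \emph{subfield} of $E(y)$ we mean a $K$-subalgebra $L$ which is a field. Its identity $p$ need not be $1$. Put $d(L)=\dim_LpV_y$. At a place $v$, each index $i$ with $(p_v)_{ii}=1$ defines a $K$-embedding $L\to K_v$, $a\mapsto(a_v)_{ii}$. The indices defining the same embedding form a \emph{class} of $L$ at $v$. The module $p_vK_v^n$ is free of rank $d(L)$ over $L\otimes K_v$. Hence $v$ splits completely in $L$, and there are $[L:K]$ classes, each with $d(L)$ elements. Put
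$$H_L=\prod_{v\in\cS}\ \prod_{Q\text{ a class at }v}\SL(K_v^Q)\cong\SL_{d(L)}(L\otimes_K\KS).$$
This group is normalized by $T$. If $p=1$, the centralizer of $L$ in $G$ is $TH_L$. The stabilizer of $y$ in $H_L$ is an $\cS$-arithmetic lattice, so $H_Ly$ is closed and of finite volume. By strong approximation \cite[Theorem 7.12]{PR}, the product of this lattice with any one factor $\SL(K_v^Q)$ is dense in $H_L$.

For an idempotent $p\in E(y)$ of rank $m\geq1$, put $G_p=H_{Kp}=\SL(p\KS^n)$. Identify $p\KS^n$ with $\KS^m$, and write $pV_y=\delta g'K^m$ with $\delta$ diagonal and $g'\in\SL_m(\KS)$. The map $hy\mapsto\delta^{-1}h\delta g'\Gamma'$ identifies $G_py$ with $\SL_m(\KS)/\Gamma'$ for an $\cS$-arithmetic group $\Gamma'$. Under it $T_p$ becomes the diagonal group, and the algebra attached to $y$ becomes $pE(y)$. So results on $\mathbf{SL}_m$ can be applied inside $G_py$.

For $w\in p\KS^n$, let $\nu_p(w)\in\KS$ be the product of its $m$ coordinates.

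\begin{lem}\label{bounded}
Let $y=\pi(g)$, and let $p\in E(y)$ be a nonzero idempotent.
\begin{enumerate}
\item[(a)] $p$ is bounded if and only if $\|\nu_p\|$ is bounded away from $0$ on the nonzero vectors of $g\OO^n\cap p\KS^n$.
\item[(b)] If $p$ is bounded, the only rational coordinate submodules of $p\KS^n$ are $0$ and $p\KS^n$. In particular, $p$ is a block.
\item[(c)] If $p$ is the identity of a subfield $L$ with $d(L)=1$, then $p$ is bounded.
\end{enumerate}
\end{lem}

{\bf Proof.} (a) By Mahler's criterion, $p$ is bounded exactly when the $T_p$-translates of these vectors stay away from $0$. The function $\nu_p$ is $T_p$-invariant, which gives one implication. Conversely, if $\|\nu_p(w)\|$ is small, then by (\ref{dir}) there is a unit $\xi$ such that $\nu_p(\xi w)$ is small at every place. An element of $T_p$ then makes all coordinates of $\xi w$ small.

(b) The function $\|\nu_p\|$ vanishes on a proper coordinate submodule.

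(c) We have $pV_y=Lw_0$, where no coordinate of $w_0$ in $p\KS^n$ vanishes, and $\nu_p(aw_0)=\mathrm N_{L/K}(a)\nu_p(w_0)$. The elements $a$ with $aw_0\in g\OO^n$ have bounded denominators, so (a) applies. \qed

\begin{lem}\label{generate}
Let $X$ be closed and $T$-invariant, let $y\in X$, and let $L$ be a subfield of $E(y)$. Let $N\subset G$ be a subgroup normalized by $T$ with $Ny\subset X$. Join $i$ and $j$ by an edge whenever $1+K_{v_0}e_{ij}\subset N$. If every class of $L$ at $v_0$ spans a connected subgraph, then $H_Ly\subset X$.
\end{lem}

{\bf Proof.} The theorem of Shah and Weiss \cite[Theorem 1]{SW} says the following. If $F_1\subset F_2\subset F_3$ are connected real algebraic groups and $F_1$ is epimorphic in $F_2$, then every closed $F_1$-invariant subset of a quotient of $F_3$ by a lattice is $F_2$-invariant. It applies when $F_2=\SL_2(K_{v_0})$ and $F_1$ is the identity component of a Borel subgroup. As noted in \cite[\S6.7]{T3}, the conclusion carries over to closed subsets $X'$ of $G/\Gamma$. Indeed, let $J$ be a compact open subgroup of the non-archimedean part of $G$. Then $J\backslash G/\Gamma$ is a disjoint union of quotients of the archimedean part by lattices. The theorem applies to $JX'$, and $X'=\bigcap_JJX'$.

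The set $X'=\overline{TNy}\subset X$ is $TN$-invariant. It is therefore invariant under $\SL(K_{v_0}^{\{i,j\}})$ for each edge $\{i,j\}$, and hence under $H_L\cap G_{v_0}$. By strong approximation it contains $H_Ly$. \qed

\subsection{Merging bounded blocks}

\begin{prop}\label{merge}
Suppose that $E(x)$ is a field and that $Tx$ is unbounded. Then $X=\overline{Tx}$ contains an orbit $H_Ly$, where $L$ is a subfield of $E(y)$ with identity $1$ and $d(L)\ge2$.
\end{prop}

{\bf Proof.} \emph{Step 1: a point with bounded blocks.} If $1\ne\lambda\in R(y)$, the projections onto the weight spaces of $\lambda$ lie in $E(y)$. So by Proposition \ref{cusp} some point of $X$ has at least two blocks. A point $y\in X$ with the largest possible number of blocks has only bounded blocks. Indeed, if $p$ were unbounded, Proposition \ref{cusp} applied in $G_py$ would give a point of $\overline{T_py}$ at which $p$ splits and the other blocks remain rational.

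Now consider all points of $X$ which have at least two blocks, all of them bounded. Among them choose $y$ with the \emph{fewest} blocks $p_1,\dots,p_l$. After a translation by $\mathcal N_G(T)$ we may assume that each $p_j$ is the same matrix at all places. The groups $G_{p_j}$ commute, and each $T_{p_j}y$ is bounded in $G_{p_j}y$. Hence
$$Y=\overline{T_{p_1}\cdots T_{p_l}y}$$
is a compact subset of $X\cap G_{p_1}\cdots G_{p_l}y$. By Lemma \ref{bounded}(b), the blocks of every point of $Y$ are $p_1,\dots,p_l$, and they are bounded.

\emph{Step 2: a $T$-invariant unipotent group.} Let $m$ be the rank of $p_1$, and let $\lambda(s)=s^{n-m}p_1+s^{-m}(1-p_1)$. Then $\lambda\in R(y)\setminus R(x)$. Apply Proposition \ref{isolation}, and then Lemma \ref{line} with a single weight. We obtain $(1+W)y\subset X$ for a nonzero submodule $W\subset\mathfrak n$ rational at $y$. Here $\mathfrak n$ is one of $p_1\Mat(1-p_1)$ and $(1-p_1)\Mat p_1$. Among all such pairs $(y,W)$, with $y$ now ranging over $Y$, choose one with $W$ of maximal rank.

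Choose integers $m_1,\dots,m_n$ divisible by $n!$, with sum $0$, such that the differences $m_i-m_j$, $i\ne j$, are pairwise distinct. Let $\xi$ be a unit with $|\xi|_v\ne1$ for all $v$, and put $a=\operatorname{diag}(\xi^{m_1},\dots,\xi^{m_n})$. Then $a\in\mu(\xi)T_{p_1}\cdots T_{p_l}$, where $\mu\in R(y)$ is scalar on each block. Replacing $\xi$ by a power, we may assume that $\mu(\xi)$ fixes every point of $Y$. Thus $aY=Y$.

At each place, the eigenvalues of conjugation by $a$ on $\mathfrak n$ have distinct absolute values. So $a^kWa^{-k}$ converges, as $k\to\infty$, to a coordinate submodule $W'$ with the same dimension as $W$ at each place. If $y'\in Y$ is a limit point of $a^ky$, then $(1+W')y'\subset X$. By Lemma \ref{hull} the same holds for the hull of $W'$ at $y'$. By maximality this hull is $W'$. Choose distinct blocks $p,p'$ with $pW'p'\ne0$, and replace $(y,W)$ by $(y',pW'p')$. Now $W\subset p\Mat p'$ is a nonzero coordinate submodule, rational at $y$, and $(1+W)y\subset X$.

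\emph{Step 3: the field $L$.} At each place $v$, form the bipartite graph on the indices of $p+p'$ which has an edge $\{i,j\}$ whenever $e_{ij}\in W_v$. The span of $W\KS^n$ is a nonzero rational coordinate submodule of $p\KS^n$. The common kernel of $W$ in $p'\KS^n$ is a proper rational coordinate submodule. By Lemma \ref{bounded}(b), the former is $p\KS^n$ and the latter is $0$. So the graphs have no isolated vertices.

A matrix commutes with $e_{ij}$ exactly when its $i$-th column and $j$-th row vanish off the diagonal and its $i$-th and $j$-th diagonal entries agree. Hence the centralizer of $W$ in $p\Mat p+p'\Mat p'$ consists of the diagonal matrices which are constant on the components of the graphs. This centralizer is rational at $y$. Let $L\subset E(y)$ be its algebra of rational elements. Every component contains an index of $p$, so multiplication by $p$ embeds $L$ in the field $pE(y)$. Thus $L$ is a subfield with identity $p+p'$. Its classes are the components, so $d(L)\ge2$. Lemma \ref{generate} with $N=1+W$ gives $H_Ly\subset X$.

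\emph{Step 4: $p+p'=1$.} By weak approximation there is a field extension $L'/L$ of degree $d(L)$ in which all places above $\cS$ split completely. Embed it in $\operatorname{End}_L((p+p')V_y)$. It is diagonalizable on each $K_v^Q$, so $hL'h^{-1}\subset D$ for some $h\in H_L$. By Lemma \ref{bounded}(c), $p+p'$ is a bounded block of $hy\in X$. The other $p_j$ remain bounded blocks, because $h$ commutes with $p_j$ and $T_{p_j}$. So $hy$ has $l-1$ blocks, all bounded. The choice of $l$ forces $l=2$. \qed

\subsection{Shrinking the field}
The next proposition follows the scheme of \cite{LW}.

\begin{prop}\label{shrink}
Let $X=\overline{Tx}$ contain $H_Ly$, where $L$ is a subfield of $E(y)$ with identity $1$ and $d=d(L)\ge2$. If $L\not\subset E(x)$, then $H_{L'}y'\subset X$ for some proper subfield $L'\subset L$ and some $y'\in H_Ly$.
\end{prop}

{\bf Proof.} Put $m=[L:K]\ge2$. Let $Z\subset T$ be the group of elements of $L\otimes\KS$ of norm one over $\KS$. It centralizes $H_L$. The norm one torus is $K$-anisotropic, so the stabilizer $\Theta$ of $y$ in $Z$ is cocompact in $Z$. It fixes every point of $H_Ly$.

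For each $v$ fix $\theta_v\in K_v$ with $|\theta_v|_v>1$. Let $\mathcal B$ be the countable set of nontrivial elements of the groups $T_v\cap H_L$ whose diagonal entries at $v$ are powers of $\theta_v$. By the Mautner phenomenon, an $L^2$-function on $H_Ly$ fixed by some $b\in\mathcal B$ is fixed by a factor $\SL(K_v^Q)$. By strong approximation it is constant. So each $b\in\mathcal B$ is ergodic. Replacing $y$ by a typical point of $H_Ly$, we may assume that
\begin{equation}\label{generic}
\text{every point of $H_Ly$ is a limit point of $(b^ky)_{k\ge0}$, for all }b\in\mathcal B.
\end{equation}

\emph{Step 1: a transverse element.} Choose $h_k\to e$ in $G$ with $h_ky\in Tx$. As $L\not\subset E(x)$, no $h_k$ centralizes $L$. Passing to a subsequence, we find a place $v$ and a class $Q$ at $v$ such that the $Q\times Q^c$ submatrix of $h_k$ at $v$ is nonzero for all $k$. Let $z\in Z\cap T_v$ be $\theta_v^{m-1}$ on $Q$ and $\theta_v^{-1}$ on $Q^c$. Conjugation by $z$ expands this submatrix, contracts the $Q^c\times Q$ submatrix, and changes nothing else. So for suitable $n_k\ge0$, along a subsequence,
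$$z^{n_k}h_kz^{-n_k}\to1+w,$$
where $w\ne0$ is supported on $Q\times Q^c$ at $v$. We may also assume that $z^{n_k}y\to z'y$ with $z'\in Z$. Then $(1+w)z'y\in X$. Replacing $w$ by $z'^{-1}wz'$, we get $(1+w)y\in X$.

\emph{Step 2: a root group.} Choose $i\in Q$ and $j\notin Q$ with $w_{ij}\ne0$. Since $d\ge2$, there are integers $m_1,\dots,m_n$, divisible by $d$ and with sum $0$, which vanish at $i$ and $j$, are negative on $Q\setminus\{i\}$, and are positive on $Q^c\setminus\{j\}$. Let $a=\operatorname{diag}(\theta_v^{m_1},\dots,\theta_v^{m_n})\in T_v$. Then $a^kwa^{-k}\to w_{ij}e_{ij}$. Averaging the exponents over each class, we can write $a\in bZ$ with $b\in\mathcal B$. By (\ref{generic}) and the compactness of $Z/\Theta$, a subsequence of $a^ky$ converges to a point of $Zy$. As in Step 1, we obtain $(1+se_{ij})y\in X$ for some $s\in K_v^*$.

An element of $\mathcal B$ at another place commutes with $1+se_{ij}$. So (\ref{generic}) gives $(1+se_{ij})H_Ly\subset X$. Conjugating by $T_v\cap H_L$, and using $d\ge2$ again, we get
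\begin{equation}\label{root}
(1+K_ve_{ij})H_Ly\subset X.
\end{equation}

\emph{Step 3: the field $L'$.} Label the elements of every class, at every place, by $1,\dots,d$. Do this so that at $v$ the index $i$ has label $1$ and $j$ has label $d$. Let $\epsilon_k\in D$ be the idempotent selecting the indices with label $k$. The vectors $f_k=\epsilon_k(1,\dots,1)$ form a basis of $\KS^n$ over $L\otimes\KS$. Some $h\in H_L$ takes an $L$-basis of $V_y$ to $cf_1,f_2,\dots,f_d$, with $c\in(L\otimes\KS)^*$. Put $y'=hy$. Then $E(y')$ contains $\bigoplus_kL\epsilon_k$, so it spans $D$ over $\KS$.

Let $W\subset\epsilon_1\Mat\epsilon_d$ be the hull of $K_ve_{ij}$ at $y'$. Left and right multiplication by $E(y')$ preserve $K_ve_{ij}$, hence $W$. So $W$ is a $D$-bimodule, that is, a coordinate submodule. Let
$$N_0=H_L\cap\Big(1+\sum_{k<k'}\epsilon_k\Mat\epsilon_{k'}\Big).$$
This group commutes with $1+\epsilon_1\Mat\epsilon_d$. By (\ref{root}), $N_0(1+K_ve_{ij})y'\subset X$. By Lemma \ref{hull}, $Ny'\subset X$ for the group $N=N_0(1+W)$, which is normalized by $T$.

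Let $L'$ be the centralizer of $W$ in $L$. It is a proper subfield, because $i$ and $j$ lie in different classes. As $W$ is rational, $L'\otimes\KS$ is the centralizer of $W$ in $L\otimes\KS$. So the classes of $L'$ at $v_0$ are obtained by joining the classes of $L$ along the matrix units in $W_{v_0}$. Lemma \ref{generate} gives $H_{L'}y'\subset X$. \qed

\subsection{Proof of Theorem \ref{main}}
Suppose first that $E(x)$ is a field and $Tx$ is unbounded. Apply Proposition \ref{merge}, and then Proposition \ref{shrink} as long as possible. The degree $[L:K]$ drops each time, so we reach $H_Ly\subset\overline{Tx}$ with $L\subset E(x)$. The orbit $TH_Lx$ is closed, so it contains $y$. Therefore
$$H_{E(x)}x\subset TH_Lx=TH_Ly\subset\overline{Tx}.$$

In general, let $p_j$ be an unbounded block. The case just proved, applied in $G_{p_j}x$, gives $H_{L_j}x\subset\overline{Tx}$. Since $T$ normalizes $H_{L_j}$, the set $\overline{Tx}$ is $H_{L_j}$-invariant. The last assertion follows because $H_{L_j}$ is trivial when $d_j=1$. \qed

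\subsection{Proof of Corollary \ref{cor}}
(a) The first claim is a special case of the theorem. By Lemma \ref{bounded}(c), $d_1\ge2$. If $n$ is prime, this forces $E(x)=K$ and $C(x)=G$. If $n=2$ and there are two blocks, then $C(x)=T$ and $Tx$ is closed.

(b) By (i), $V_x$ has a complete flag of $K$-subspaces $V_k$ whose completions at $v$ are coordinate subspaces. If $p$ is a block of rank at least $2$, then $\dim pV_k=1$ for some $k$. The form $\nu_p$ vanishes at $v$ on $pV_k$, so $p$ is unbounded by Lemma \ref{bounded}(a). Blocks of rank $1$ have $d_j=1$.

(c) The hypothesis passes to commensurable lattices. So for a bounded block $p_j$ the stabilizer of $x$ in $T_{p_j}$ is cocompact. It lies in $E(x)$ and contains an element with distinct eigenvalues on $p_jK_{v_0}^n$. Hence $d_j=1$, and Theorem \ref{main} applies to every $x$. \qed

\section{A number theoretical application}

We prove Theorem \ref{forms}. Write $f=\nu\circ\ell$, where $\ell=(l_1,\dots,l_m):\KS^n\to\KS^m$ and $\nu$ is the product of the coordinates. Let $M$ be the closure of $\ell(\OO^n)$. Since $\OO^n$ is Zariski dense, it contains $m$ vectors whose images form a $\KS$-basis of $\KS^m$. Let $\Lambda\subset\ell(\OO^n)$ be the $\OO$-span of these images. It is discrete and cocompact.

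\subsection{The case of discrete $M$}
Here $\Lambda\subset\ell(\OO^n)\subset c^{-1}\Lambda$ for an integer $c\ge1$. So it suffices to prove the alternative for $\nu(\Lambda)$. The case $m=1$ is trivial. For $m\ge2$, after multiplying by a diagonal matrix we may assume that $\Lambda=g\OO^m$ with $g\in\SL_m(\KS)$. Take $\Gamma=\SL_m(\OO)$ and $x=\pi(g)$.

Suppose that all blocks of $x$ are bounded. The group $\bigoplus_j(\Lambda\cap p_j\KS^m)$ has finite index in $\Lambda$, and $\nu(w)=\prod_j\nu_{p_j}(p_jw)$. By Lemma \ref{bounded}(a) there is $\varepsilon>0$ such that every $w\in\Lambda$ has $\nu(w)=0$ or $\|\nu(w)\|\ge\varepsilon$. So $0$ is isolated.

Suppose that $p_j$ is unbounded. By Theorem \ref{main}, for every $h\in H_{L_j}$ we have $hg=\lim t_ig\gamma_i$ with $t_i\in T$ and $\gamma_i\in\Gamma$. Hence $\nu(h\Lambda)\subset\overline{\nu(\Lambda)}$. Choose $w\in\Lambda$ with no zero coordinate at any place. Every class $Q$ of $L_j$ has at least two elements, so $\SL(K_v^Q)$ is transitive on the nonzero vectors of $K_v^Q$. Thus $\nu(H_{L_j}w)=\KS$, and $\nu(\Lambda)$ is dense.

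\subsection{The case of non-discrete $M$}
Apply Lemmas \ref{single} and \ref{line} to $M/\Lambda$, with the units acting by scalars. We get $\KS w_0\subset M$ for some nonzero $w_0\in\Lambda$. At each place choose an index $i$ with $w_{0,i}\ne0$. Choose $w_1\in\Lambda$ such that, at each place, $w_{1,j}w_{0,i}\ne w_{1,i}w_{0,j}$ for all $j\ne i$. This excludes only finitely many proper subspaces of $K\Lambda$. The polynomial $s\mapsto\nu(w_1+sw_0)$ then has a simple root in each $K_v$. So its image contains a neighbourhood $J$ of $0$ in $\KS$. For nonzero $c\in\OO$,
$$c^mJ\subset\nu(cw_1+\KS w_0)\subset\nu(M)\subset\overline{f(\OO^n)}.$$
Since $\KS/\OO$ is compact, $c$ can be taken arbitrarily large at all places simultaneously. Hence $f(\OO^n)$ is dense.

\subsection{Forms which split over $K$ at one place}
Let $f$ be non-rational, and let $f_v$ be a multiple of a product of linear forms over $K$. If every $f_{v'}$ vanished on the $K$-points of the $m$ corresponding hyperplanes, then $f$ would be rational. So there is $z\in\OO^n$ with $f_v(z)=0$ and $f(z)\ne0$. Choose a unit $\xi$ with $|\xi|_{v'}<1$ for all $v'\ne v$. The values $f(\xi^kz)$ are nonzero and tend to $0$. So $0$ is not isolated, and the theorem is proved. \qed

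\section{Examples}

\subsection{Forms with no rational factor}
Let $K=\Q$ and $\cS=\{\infty,p,q\}$. Let $f_\infty=(x_1-\alpha x_2)(x_1-\beta x_2)$, where $\alpha\ne\beta$ are irrational and $\alpha$ is not badly approximable. Let $f_p$ and $f_q$ be \emph{arbitrary} split non-degenerate binary quadratic forms. There are $z_k\in\Z^2$ with $0<|f_\infty(z_k)|<(pq)^{-3k}$. The values $f((pq)^kz_k)$ are nonzero and tend to $0$. By Theorem \ref{forms}, $f(\Z[1/pq]^2)$ is dense in $\R\times\Q_p\times\Q_q$.

\subsection{The hypotheses $r\ge3$ and {\rm(U)}}
For $r=2$, a non-closed locally divergent orbit of $\mathbf{SL}_2$ has a non-homogeneous closure \cite[Theorem 1.2]{T3}. Now let $K$ be a CM-field with at least three archimedean places, and let $\cS$ consist of these places. Then (U) fails, and \cite[Theorem 8.1]{T3} gives a locally divergent orbit of $\mathbf{SL}_2$ with non-homogeneous closure. In both cases the orbit is unbounded and neither closed nor dense, so the conclusion of Corollary \ref{cor}(a) fails. By the remark following \cite[Theorem 8.1]{T3}, the closure in Theorem \ref{general} need not be homogeneous for general $\G$.

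\begin{thebibliography}{DGL}

\bibitem[Be]{Be} D.~Berend, \emph{Multi-invariant sets on compact abelian groups}, Trans. Amer. Math. Soc. 286 (1984), 505--535.

\bibitem[Bo1]{Bo} A.~Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem[Bo2]{Bo2} A.~Borel, \emph{Some finiteness properties of adele groups over number fields}, Publ. Math. IH\'ES 16 (1963), 5--30.

\bibitem[Bos]{Bos} M.~Boshernitzan, \emph{Elementary proof of Furstenberg's Diophantine result}, Proc. Amer. Math. Soc. 122 (1994), 67--70.

\bibitem[CS]{CS} J.~W.~S.~Cassels and H.~P.~F.~Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A 248 (1955), 73--96.

\bibitem[DGL]{DGL} N.-T.~Dang, N.~Gargava and J.~Li, \emph{Density of shapes of periodic tori in arbitrary rank}, arXiv:2611.39831.

\bibitem[EKL]{EKL} M.~Einsiedler, A.~Katok and E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

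\bibitem[EK]{EK} M.~Einsiedler and D.~Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. 143 (2007), 689--702.

\bibitem[EL]{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. 181 (2015), 993--1031.

\bibitem[F]{F} H.~Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.

\bibitem[LW]{LW} E.~Lindenstrauss and B.~Weiss, \emph{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems 21 (2001), 1481--1500.

\bibitem[M]{M} G.~A.~Margulis, \emph{Problems and conjectures in rigidity theory}, in: Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000, 161--174.

\bibitem[Mau]{Mau} F.~Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. 171 (2010), 557--570.

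\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem[SW]{SW} N.~Shah and B.~Weiss, \emph{On actions of epimorphic subgroups on homogeneous spaces}, Ergodic Theory Dynam. Systems 20 (2000), 567--592.

\bibitem[Sh]{Sh} U.~Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. 173 (2011), 543--557.

\bibitem[T1]{T1} G.~Tomanov, \emph{Values of decomposable forms at $S$-integral points and orbits of tori on homogeneous spaces}, Duke Math. J. 138 (2007), 533--562.

\bibitem[T2]{T2} G.~Tomanov, \emph{Locally divergent orbits on Hilbert modular spaces}, Int. Math. Res. Not. (2013); arXiv:1012.6006.

\bibitem[T3]{T3} G.~Tomanov, \emph{Closures of locally divergent orbits of maximal tori and values of homogeneous forms}, Ergodic Theory Dynam. Systems 41 (2021). Numbering follows arXiv:1801.02497.

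\end{thebibliography}

\end{document}
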